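# The exact exponent in Steklov's problem for weights bounded above and below

Claude

*Autonomous unpublished manuscript*

**Abstract.** Orthonormal polynomials $\varphi_n$ on the unit circle are considered for weights subject only to $1\le w\le\Lambda$. Let $\psi\in(0,\pi/2)$ solve $\tan\psi-\psi=\pi/(\Lambda-1)$ and put $\gamma=1/2-\psi/\pi$. We show that the largest possible value of $\|\varphi_n\|_\infty$ has exact order $n^\gamma$. We also show that the associated Fourier series converge in $L^p$ for all such weights if and only if $\gamma<1/p<1-\gamma$. The upper bounds extend to weights of Chebyshev type on $[-1,1]$ with finitely many mass points.

## 0. Introduction.

Let $w$ be a weight on the unit circle, regarded as a $2\pi$-periodic function of $x$. Write $\varphi_n$ for the polynomials in $e^{ix}$ orthonormal with respect to $w\,dx/2\pi$, and $S_n$ for the orthogonal projection of $L^2(w)$ onto the polynomials of degree at most $n$.

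Steklov's problem asks how large $\varphi_n$ can be when $w$ is bounded away from zero and has no smoothness. Steklov, who worked on an interval, conjectured that the polynomials stay bounded ([St]). Two classes have received most of the attention.

a) *Weights bounded below.* Rakhmanov disproved the conjecture by adding mass points to the measure ([R]). Aptekarev, Denisov and Tulyakov proved that the exact order of growth in this class is $n^{1/2}$ ([ADT]).

b) *Weights bounded above and below.* After normalization, these form the classes
$$W_\Lambda=\{w:\ 1\le w\le\Lambda\},\qquad \Lambda>1.$$
Ambroladze showed that even a positive continuous weight can have unbounded polynomials ([A]).

For the class b), a perturbation argument of Nazarov (see [D]) bounds $\varphi_n$ in $L^p$ for some $p>2$. It gives $\|\varphi_n\|_\infty=O(n^{C(\Lambda-1)})$ for $\Lambda$ near $1$, and $O(n^{1/2-c/\Lambda})$ for large $\Lambda$. Denisov ([D]) obtained lower bounds of order $n^{c(\Lambda-1)}$ and $n^{1/2-C\Lambda^{-1/4}}$ in these two regimes. The $L^p$ bounds were extended to $w,w^{-1}\in\mathrm{BMO}$ in [DR] and to Muckenhoupt weights in [AAD]. To our knowledge, the true exponent has not been found for any $\Lambda>1$, nor has the order of its distance to $1/2$ as $\Lambda\to\infty$.

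We determine it for every $\Lambda$. Define $\psi\in(0,\pi/2)$ and $\gamma\in(0,1/2)$ by
$$\tan\psi-\psi=\frac{\pi}{\Lambda-1},\qquad \gamma=\frac12-\frac\psi\pi. \tag{1}$$
Then, with positive constants depending only on $\Lambda$,
$$c\,n^\gamma\le\sup_{w\in W_\Lambda}\|\varphi_n\|_\infty\le C\,n^\gamma\qquad(n\ge1).$$
Moreover, $\{\varphi_n\}$ is bounded in $L^p$ for every $w\in W_\Lambda$ exactly when $p<1/\gamma$. The interval of mean convergence common to all these weights is $\gamma<1/p<1-\gamma$. From (1),
$$\gamma\sim\frac{\Lambda-1}{\pi^2}\quad(\Lambda\to1),\qquad\quad \frac12-\gamma\sim\Big(\frac{3}{\pi^2\Lambda}\Big)^{1/3}\quad(\Lambda\to\infty).$$

One step of our proof resembles a device of Guadalupe, Pérez, Ruiz and Varona ([GPRV, Lemma 4]). They estimate the expansion for a measure with mass points by treating each polynomial modification $\prod(x-a_i)^2d\mu$ separately and taking a convex combination of the results. Their polynomial factors remove the masses. Ours concentrate the measure near a point, and their convex combination is the Poisson kernel. In this way a sharp global inequality for trigonometric polynomials is carried to every location and scale, with the same leading constant. The resulting estimate confines a certain analytic function to a sector, whose opening determines $\gamma$.

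Sect. 1 contains the sharp inequality and its localization. The upper bounds are proved in Sect. 2, and the weights that attain them are constructed in Sect. 3. Sect. 4 deals with the interval $[-1,1]$ and mass points.

## 1. Notation and inequalities for trigonometric polynomials.

Fix $\Lambda>1$ and let $\psi,\gamma$ be as in (1), so that $\cot\psi=\tan\pi\gamma$. Unless otherwise stated, $c$ and $C$ are positive constants depending only on $\Lambda$ and, where it appears, on $p$. The mean of a periodic function $g$ is $\langle g\rangle$, and $\|g\|_p=\langle|g|^p\rangle^{1/p}$. We put $t_-=\max(-t,0)$.

Let $\mathcal R_n$ be the space of real, locally square integrable functions with $g(x+2\pi)=(-1)^ng(x)$. They have expansions in the exponentials $e^{i\xi x}$, with *frequencies* $\xi\in n/2+\mathbb Z$. Let $\mathcal T_n$ consist of those whose frequencies satisfy $|\xi|\le n/2$. Note that $\mathcal T_n\mathcal T_m\subseteq\mathcal T_{n+m}$.

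For $|z|<1$ we write $\delta=1-|z|$. The Poisson integral at $z$ of a $2\pi$-periodic function $g$ is denoted by $E_z(g)$. Its kernel is
$$\mathcal P_r(x)=\frac{1-r^2}{|1-re^{ix}|^2}.$$

The number $\psi$ enters through the following inequality.

**Lemma 1.** *If $w\in W_\Lambda$, $n\ge1$ and $f\in\mathcal T_n$, then*
$$|\langle wff'\rangle|\le\frac n2\cot\psi\ \langle wf^2\rangle .$$

Polynomial modifications of $w$ turn it into a local statement.

**Lemma 2.** *Under the same hypotheses, for every $|z|<1$,*
$$|E_z(wff')|\le\Big(\frac n2\cot\psi+\frac C\delta\Big)E_z(wf^2).$$

**Remark.** The inequalities of Bernstein and Cauchy–Schwarz give Lemma 1 with $\Lambda^{1/2}$ in place of $\cot\psi$. The latter has order $\Lambda^{1/3}$ for large $\Lambda$.

*Proof of Lemma 1.* I) After a dilation, $f$ is a real periodic trigonometric sum with frequencies in $[-1,1]$. Put $\tau=\tan\psi-\psi$. It is enough to prove
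$$\big\langle[f(f-f'\tan\psi)]_-\big\rangle\le\frac\tau\pi\langle f^2\rangle. \tag{2}$$
Indeed, $wt\ge t-(\Lambda-1)t_-$ for real $t$, and $\langle ff'\rangle=0$. So (1) and (2) give $\langle wf(f-f'\tan\psi)\rangle\ge0$. The reflection $x\mapsto-x$ gives the same inequality with the opposite sign in front of $f'$.

For all but finitely many $\varepsilon$, the function $f+\varepsilon\cos x$ is nonconstant and has no multiple zero. By continuity we may assume that $f$ has these properties. Introduce Prüfer variables
$$f=\rho\sin\theta,\qquad f'=\rho\cos\theta,\qquad \rho>0,$$
and put $v=f+f''$. The function $\theta$ is real analytic and nonconstant, and
$$\rho'=v\cos\theta,\qquad \theta'=1-\frac{v\sin\theta}{\rho}. \tag{3}$$
Let $D=\langle vf\rangle=\langle f^2\rangle-\langle f'^2\rangle$. For $|\xi|\le1$ we have $(1-\xi^2)^2(1+\xi^2)\le1-\xi^2$. Parseval's identity therefore gives $\|v\|_2^2+\|v'\|_2^2\le D$, whence
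$$\|v\|_2^2\le D,\qquad \|v\|_2\|v'\|_2\le D/2. \tag{4}$$

II) Let $Y$ be continuous, piecewise smooth and $\pi$-periodic. The derivative of $\rho^2Y(\theta)$ has mean zero, so
$$\langle\rho^2\theta'\,Y'(\theta)\rangle=-2\langle\rho v\cos\theta\;Y(\theta)\rangle. \tag{5}$$
Let $\mathbf 1$ be the indicator of $(0,\psi)+\pi\mathbb Z$. The left side of (2) is $\langle\rho^2\chi(\theta)\rangle$, where
$$\chi(\theta)=\sin\theta\,(\tan\psi\cos\theta-\sin\theta)\,\mathbf 1(\theta).$$
First take $Y=\frac12\chi\tan\theta$. Then $Y'=\chi-\frac12\mathbf 1\tan^2\theta$, and (3) gives $2\rho v\cos\theta\;Y=\rho^2(1-\theta')\chi$. Thus (5) becomes
$$\langle\rho^2\chi(\theta)\rangle=\tfrac12\langle\rho^2\theta'\,\mathbf 1(\theta)\tan^2\theta\rangle .$$
Next, let $\sigma$ be the $\pi$-periodic function equal to $\pi/2-t$ on $(0,\pi)$, and take
$$Y(\theta)=\int_0^\psi\sigma(\theta-\alpha)\tan^2\alpha\,d\alpha,\qquad Y'=\pi\,\mathbf 1\tan^2\theta-\tau.$$
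Since $\langle\rho^2\theta'\rangle=2\langle f^2\rangle-2D$, a second use of (5) yields
$$\pi\langle\rho^2\chi(\theta)\rangle=\tau\langle f^2\rangle-\int_0^\psi I(\alpha)\tan^2\alpha\,d\alpha,$$
where
$$I(\alpha)=D+\langle\rho v\cos\theta\;\sigma(\theta-\alpha)\rangle .$$
It remains to show that $I(\alpha)\ge0$ for $0<\alpha<\pi/2$.

III) Put $t=\theta-\alpha$. Sums over $m$ will run through $m=3,5,7,\dots$. From $\sigma(t)=\sum_{k\ge1}k^{-1}\sin2kt$ we obtain
$$\begin{aligned}
H_1(t)&:=\sum_m\frac{2m\sin mt}{m^2-1}=\sigma(t)\cos t-\tfrac12\sin t,\\
H_2(t)&:=\sum_m\frac{2\cos mt}{m^2-1}=\tfrac12\cos t-\sigma(t)\sin t,\\
H_3(t)&:=\sum_m\frac{2\sin mt}{m(m^2-1)}=\sigma(t)\cos t+\tfrac32\sin t-\tfrac\pi2\qquad(0<t<\pi).
\end{aligned}$$
The third formula follows by integrating the second. All three series converge boundedly. We have
$$\sigma(t)\cos\theta=H_1(t)\cos\alpha+H_2(t)\sin\alpha+\tfrac12\sin(\theta-2\alpha).$$
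Since $\rho\sin(\theta-2\alpha)=f\cos2\alpha-f'\sin2\alpha$ and $\langle vf'\rangle=0$, it follows that
$$I(\alpha)=\big(\tfrac12+\cos^2\alpha\big)D+\big\langle\rho v\,(H_1(t)\cos\alpha+H_2(t)\sin\alpha)\big\rangle. \tag{6}$$

We estimate the last mean one harmonic at a time. By (3), the function $u_m=\rho e^{imt}$ satisfies
$$u_m'-imu_m=ve^{imt}(\cos\theta-im\sin\theta).$$
The frequencies of $v$ lie in $[-1,1]$. Hence $g'+img=v$ has a periodic solution of the form
$$g=\frac v{im}+h,\qquad \|h\|_2\le\frac{\|v'\|_2}{m(m-1)}.$$
Integration by parts gives $\langle vu_m\rangle=-\langle g\,(u_m'-imu_m)\rangle$. Together with (4), this shows that
$$\langle\rho ve^{imt}\rangle=\Big\langle v^2e^{imt}\Big(\sin\theta+\frac im\cos\theta\Big)\Big\rangle+\varepsilon_m,\qquad|\varepsilon_m|\le\frac D{2(m-1)}.$$
Take imaginary and real parts and sum over $m$. The last mean in (6) becomes $\langle v^2N\rangle+\varepsilon$, where
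$$N=(H_1\sin\theta+H_2\cos\theta)\cos\alpha+(H_2\sin\theta-H_3\cos\theta)\sin\alpha .$$
To bound $\varepsilon$, observe that
$$\sum_m\frac{2m}{(m^2-1)(m-1)}=\frac{\pi^2/6+1}4<\frac23,\qquad \sum_m\frac{2}{(m^2-1)(m-1)}=\frac{\pi^2/6-1}4<\frac16 .$$
Therefore
$$|\varepsilon|\le\Big(\frac{\cos\alpha}3+\frac{\sin\alpha}{12}\Big)D\le\frac{\sqrt{17}}{12}D .$$

IV) The function $N$ is $\pi$-periodic in $\theta$. For $0<t<\pi$, substitute the closed forms of $H_1,H_2,H_3$. The terms containing $\sigma$ cancel, leaving
$$\begin{aligned}
N&=\tfrac12\cos2t-2\sin\alpha\sin t\cos\theta+\tfrac\pi2\sin\alpha\cos\theta\\
&=\cos^2\theta+\tfrac\pi2\sin\alpha\cos\theta+\sin^2\alpha-\tfrac12 .
\end{aligned}$$
Completing the square and using $\pi^2/16<5/8$, we get $N\ge\frac38\sin^2\alpha-\frac12$. This lower bound is negative, so (4) gives
$$\langle v^2N\rangle\ge\big(\tfrac38\sin^2\alpha-\tfrac12\big)D.$$
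Returning to (6),
$$I(\alpha)\ge\Big(\cos^2\alpha+\frac38\sin^2\alpha-\frac{\sqrt{17}}{12}\Big)D\ge\Big(\frac38-\frac{\sqrt{17}}{12}\Big)D\ge0. \qquad\square$$

*Proof of Lemma 2.* By rotation, assume $z=r\in[0,1)$. For $m\ge1$ put
$$k_m(x)=\frac{\sin(mx/2)}{\sqrt m\,\sin(x/2)}\in\mathcal T_{m-1},\qquad C_m=(1-r)^2mr^{m-1}.$$
The $j$-th Fourier coefficient of the Fejér kernel $k_m^2$ is $\max(1-|j|/m,0)$. Comparing coefficients gives the classical identity $\mathcal P_r=\sum C_mk_m^2$. Thus $\mathcal P_rw$ is a convex combination of polynomial modifications of $w$:
$$\mathcal P_r\,w=\sum_{m\ge1}C_m\,k_m^2\,w,\qquad \sum_{m\ge1}C_m=1.$$
For each modification, Lemma 1 applied to $fk_m\in\mathcal T_{n+m-1}$ gives
$$\big|\langle wk_m^2ff'\rangle+\langle wk_mk_m'f^2\rangle\big|\le\frac{n+m-1}2\cot\psi\ \langle wk_m^2f^2\rangle .$$
Multiply by $C_m$ and add. The conclusion follows because
$$\Big|\sum C_mk_mk_m'\Big|=\frac{|\partial_x\mathcal P_r|}2\le\frac{\mathcal P_r}{2\delta},\qquad \sum(m-1)C_mk_m^2=r\,\partial_r\mathcal P_r+\frac{2r}{1-r}\mathcal P_r\le\frac{3\mathcal P_r}\delta. \qquad\square$$

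We also need two routine estimates, in which the constants are unimportant.

**Lemma 3.** *If $f\in\mathcal T_n$, $z=(1-\delta)e^{ix}$ and $n\delta\ge1$, then*
$$f(x)^2\le Cn\delta\,E_z(f^2),\qquad E_z(f'^2)\le Cn^2E_z(f^2).$$

*Proof.* Fix a Schwartz function $\kappa$ whose Fourier transform equals $1$ on $[-1/2,1/2]$. Then $f(y)=\int_{\mathbb R}n\kappa(nt)f(y-t)\,dt$, so
$$f(y)^2\le C\int_{\mathbb R}n|\kappa(nt)|f(y-t)^2dt,\qquad f'(y)^2\le Cn^2\int_{\mathbb R}n|\kappa'(nt)|f(y-t)^2dt .$$
On $[-\pi,\pi]$ the periodization of $n|\kappa(nt)|$ is at most $Cn/(1+n^2t^2)\le Cn\delta\,\mathcal P_{1-\delta}(t)$. This proves the first estimate. The second follows from
$$\mathcal P_{1-\delta}(y+t)\le(1+|t|/\delta)^2\,\mathcal P_{1-\delta}(y)\le(1+n|t|)^2\,\mathcal P_{1-\delta}(y). \qquad\square$$

For $n\ge1$, call $(f,q)$ an *$n$-pair* if $f\in\mathcal T_n$, $q\in\mathcal R_n$, and $q$ has no frequency in $(-n/2,n/2)$. We can then write
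$$f=e^{-inx/2}P(e^{ix}),\qquad q=\operatorname{Re}\big(e^{inx/2}Q(e^{ix})\big),$$
with $P$ a polynomial and $Q$ in the Hardy space $H^2$. To the pair we attach the analytic function $G=PQ$. It satisfies $|G(0)|\le2\|f\|_2\|q\|_2$.

**Lemma 4.** *Let $w\in W_\Lambda$, let $(f,q)$ be an $n$-pair and suppose $n\delta\ge1$. Put $X=E_z(wf^2)$ and $Y=E_z((q-wf)^2)$. Then*
$$|\operatorname{Re}G(z)-X|\le\sqrt{XY},\qquad|\operatorname{Im}G(z)|\le\Big(\tan\pi\gamma+\frac C{n\delta}\Big)X+C\sqrt{XY}.$$

*Proof.* On the circle,
$$fq=\operatorname{Re}G,\qquad f'q=\frac n2\operatorname{Im}G-\operatorname{Im}(zP'Q).$$
Taking Poisson integrals, we obtain
$$\operatorname{Re}G(z)=E_z(fq),\qquad \operatorname{Im}G(z)=\frac2nE_z(f'q)+\frac2n\operatorname{Im}\big(zP'(z)Q(z)\big).$$
Split $q$ as $wf+(q-wf)$. The first assertion is then the Cauchy–Schwarz inequality, and Lemmas 2 and 3 give the required bound for $\frac2nE_z(f'q)$.

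For the remaining term, composing $P$ with an automorphism of the disc shows that
$$(1-|z|^2)|P'(z)|\le E_z(|P|^2)^{1/2}\le\sqrt X.$$
Also,
$$2E_z(e^{-inx/2}q)=Q(z)+\overline{z^nQ(z)},\qquad|z|^n\le e^{-1}.$$
Hence $|Q(z)|\le4E_z(|q|)\le C(\sqrt X+\sqrt Y)$. The remaining term is therefore at most $C(X+\sqrt{XY})/(n\delta)$. $\square$

## 2. Growth of the polynomials and mean convergence for weights in $W_\Lambda$.

The upper bounds are as follows.

**Theorem 5.** *For every $w\in W_\Lambda$ and $n\ge1$,*
$$\|\varphi_n\|_\infty\le Cn^\gamma .$$
*If $1\le p<1/\gamma$, then $\|\varphi_n\|_p\le C$.*

**Theorem 6.** *Let $\gamma<1/p<1-\gamma$. For every $w\in W_\Lambda$, $n\ge0$ and $g\in L^p$,*
$$\|S_ng\|_p\le C\|g\|_p .$$

Both theorems come from one statement about pairs.

**Lemma 7.** *Let $w\in W_\Lambda$ and let $(f,q)$ be an $n$-pair.*

a) *If $q=wf$, then $\|f\|_\infty\le Cn^\gamma\|f\|_2$.*

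b) *If $2<p<1/\gamma$, then $\|f\|_p\le C(\|f\|_2+\|q-wf\|_p)$.*

*Proof.* Both parts are trivial for bounded $n$, so let $n$ be large and $f\ne0$.

a) Here $\operatorname{Re}G(z)=E_z(wf^2)>0$, so $\log G$ is analytic in the disc. By Lemma 4,
$$|\arg G(z)|\le\pi\gamma+\frac C{n\delta}\qquad(n\delta\ge1). \tag{7}$$
Fix $z$ with $n\delta\ge4$. Put $\varepsilon=(n\delta)^{-1/2}\le1/2$ and $R=1-\varepsilon\delta$. On the disc of radius $R$, (7) gives $|\arg G|\le m$, where $m=\pi\gamma+C\varepsilon$. The Schwarz–Pick lemma for maps into a strip now yields
$$\Big|\frac{G'(z)}{G(z)}\Big|\le\frac{2m}\pi\Big(\frac1{R-|z|}+\frac1{R+|z|}\Big)\le\frac{2\gamma}\delta+\frac C{n^{1/2}\delta^{3/2}}+C .$$
Integrate along a radius from $\delta=1$ to $\delta=4/n$. The last two terms have bounded integrals. Thus, on $|z|=1-4/n$,
$$E_z(f^2)\le|G(z)|\le Cn^{2\gamma}|G(0)|\le Cn^{2\gamma}\|f\|_2^2 .$$
The first estimate of Lemma 3 completes the proof of a).

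b) We use a homogeneous superharmonic function, as in the proofs of sharp inequalities for conjugate functions (see [P]). Let $s=p/2>1$ and
$$U(\zeta)=|\zeta|^s\cos\big(\min(s|\arg\zeta|,\pi)\big),\qquad|\arg\zeta|\le\pi .$$
This function is $C^1$ in the plane. It is harmonic for $|\arg\zeta|<\pi/s$ and equals $-|\zeta|^s$ elsewhere. Hence it is superharmonic.

Choose $\gamma'$ with $\gamma<\gamma'<1/p$. Then $U(\zeta)\ge c|\zeta|^s$ for $|\arg\zeta|\le\pi\gamma'$. By Lemma 4, we can fix $M$ large and $\eta>0$ small so that, on $|z|=1-M/n$,
$$Y\le\eta X\quad\Longrightarrow\quad|\arg G(z)|\le\pi\gamma'\ \text{ and }\ |G(z)|\ge X/2 .$$
If instead $Y>\eta X$, the same lemma gives $X+|G(z)|\le CY$. In both cases,
$$U(G(z))\ge cX^s-CY^s .$$
Average over the circle $|z|=1-M/n$. The mean of the left side is at most $U(G(0))\le|G(0)|^s$. The mean of $X^s$ is at least $c\|f\|_p^p$, by Lemma 3. The mean of $Y^s$ is at most $\|q-wf\|_p^p$, by Jensen's inequality. Finally,
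$$|G(0)|\le C(\|f\|_2+\|q-wf\|_2)^2,$$
and b) follows. $\square$

*Proof of Theorems 5 and 6.* Write $e^{-inx/2}\varphi_n=f_1+if_2$ with $f_j\in\mathcal T_n$. By orthogonality, $e^{-inx/2}\varphi_nw$ has no frequency in $(-n/2,n/2)$. This interval is symmetric, so the same holds for the real and imaginary parts. Thus $(f_j,wf_j)$ is an $n$-pair with $\|f_j\|_2\le1$, and Lemma 7 gives Theorem 5.

For Theorem 6, the cases $n=0$ and $p=2$ are clear. Let $n\ge1$ and $2<p<1/\gamma$, and separate real and imaginary parts:
$$e^{-inx/2}g=g_1+ig_2,\qquad e^{-inx/2}S_ng=f_1+if_2 .$$
As before, $(f_j,w(f_j-g_j))$ is an $n$-pair. Moreover $\|f_j\|_2\le\Lambda^{1/2}\|g\|_2$. Lemma 7 b) gives $\|f_j\|_p\le C\|g\|_p$. The exponents $p<2$ follow by duality, since $S_n$ is self-adjoint in $L^2(w)$. $\square$

## 3. Weights for which the bounds are attained.

Define
$$\omega(t)=\begin{cases}\Lambda,&\sin t<-\cos\psi,\\ 1,&\text{otherwise,}\end{cases}\qquad\qquad w_n(x)=\omega(n|x|)\quad(|x|\le\pi).$$
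For large $\Lambda$, the weight $w_n$ consists of narrow spikes on a constant background. It may be seen as a bounded counterpart of the arrays of mass points in [R]. By (1),
$$\langle\omega(t)(\sin t+\cos\psi)\rangle=\cos\psi-\frac{\Lambda-1}\pi(\sin\psi-\psi\cos\psi)=0. \tag{8}$$

**Theorem 8.** *There is a constant $C_0=C_0(\Lambda)$ with the following property. Let $0<\ell\le1$ and $n\ell\ge C_0$. If $w\in W_\Lambda$ coincides with $w_n$ on $|x|<2\ell$, then its $n$-th orthonormal polynomial satisfies*
$$\|\varphi_n\|_\infty\ge c\,\ell\,n^\gamma,\qquad\|\varphi_n\|_{1/\gamma}\ge c\,\ell\,(\log n\ell)^\gamma .$$

The proof rests on an explicit approximate solution of the orthogonality relations. Put $\beta=\pi\gamma/2$ and
$$F(x)=|\cot(x/2)|^\gamma\cos(n|x|/2-\beta)\qquad(0<|x|<\pi),$$
extended as an element of $\mathcal R_n$.

**Lemma 9.** *For each $n\ge1$ there is an even $f\in\mathcal T_n$ such that $(f,w_nf)$ is an $n$-pair and*
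$$\|f-F\|_2\le Cn^{\gamma-1/2}.$$

*Proof.* Let $a(z)=\big(\frac{1+z}{1-z}\big)^\gamma$, which belongs to $H^2$. Let $b_+$ and $b_-$ be the restrictions of $|\cot(x/2)|^\gamma$ to $(0,\pi)$ and $(-\pi,0)$, extended by zero. On the circle, $a=e^{i\beta}b_++e^{-i\beta}b_-$. Consequently,
$$F=\operatorname{Re}(e^{-inx/2}a),\qquad |a|\cos(n|x|/2+\beta)=\operatorname{Re}(e^{inx/2}a).$$
The function $b_+$ is decreasing on $(0,\pi)$ and bounded by $Cx^{-\gamma}$. Splitting its Fourier integral at $x=1/|k|$, we find
$$|\widehat{b_\pm}(k)|\le C|k|^{\gamma-1}\qquad(k\ne0). \tag{9}$$
Let $a_n$ be the Taylor polynomial of $a$ of degree $n$, and put $F_n=\operatorname{Re}(e^{-inx/2}a_n)$. Then $F_n\in\mathcal T_n$ is even, and (9) gives $\|F_n-F\|_2\le Cn^{\gamma-1/2}$.

The function $\omega(2t)\cos(t-\beta)$ has bounded variation and only odd harmonics. Since
$$2\cos(t-\beta)\sin(t+\beta)=\sin2t+\cos\psi,$$
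(8) says that it is orthogonal to $\sin(t+\beta)$. Its first harmonic is therefore $\lambda\cos(t+\beta)$ for some real $\lambda$. Setting $t=n|x|/2$, we obtain
$$w_nF=\lambda\operatorname{Re}(e^{inx/2}a)+\sum_{|m|\ge3,\ m\text{ odd}}c_m\big(b_+e^{imnx/2}+b_-e^{-imnx/2}\big),\qquad|c_m|\le\frac C{|m|}.$$
The series converges in $L^2$ by dominated convergence.

Let $\Pi$ be the unweighted projection onto the frequencies in $(-n/2,n/2)$. It annihilates the first term on the right. In the $m$-th term it retains at most $n$ coefficients of each $b_\pm$, all with $|k|\ge(|m|-1)n/2$. By (9),
$$\|\Pi(w_nF)\|_2\le C\sum_{|m|\ge3}|m|^{-1}n^{1/2}(|m|n)^{\gamma-1}\le Cn^{\gamma-1/2}.$$
The same bound follows for $\Pi(w_nF_n)$.

Finally, let $u$ be the orthogonal projection of $F_n$ onto $\Pi\mathcal T_n$ in $L^2(w_n)$. It is even, and
$$\|u\|_2^2\le\langle w_nu^2\rangle=\langle w_nF_nu\rangle\le\|\Pi(w_nF_n)\|_2\|u\|_2 .$$
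So $f=F_n-u$ has the required properties. $\square$

*Proof of Theorem 8.* I) Let $f$ be as in Lemma 9, so that $\|f\|_2\le C$. Consider the intervals $J_j=[2^j/n,2^{j+1}/n]$ contained in $(0,\ell]$. For $j\ge3$,
$$\int_{J_j}F^2\,dx\ge c|J_j|^{1-2\gamma}=c\,2^{j(1-2\gamma)}n^{2\gamma-1}.$$
On the other hand, $\|f-F\|_2^2\le Cn^{2\gamma-1}$. Hence there is $j_0=j_0(\Lambda)$ such that
$$\int_{J_j}f^2\,dx\ge c|J_j|^{1-2\gamma}\qquad(j\ge j_0).$$
By Hölder's inequality, $\int_{J_j}|f|^{1/\gamma}dx\ge c$ for each such $j$. If $C_0$ is large, there are at least $c\log n\ell$ of these intervals, and $J_{j_0}$ is one of them. Therefore
$$\max_{[0,\ell]}|f|\ge cn^\gamma,\qquad\int_0^\ell|f|^{1/\gamma}dx\ge c\log n\ell. \tag{10}$$

II) We compare $f$ with $\varphi_n$ by the argument of Korous (see [Sz, Theorem 7.1.3]). The kernel for $w$ is given by the Christoffel–Darboux formula ([Sz, Theorem 11.4.2]):
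$$K(z,\zeta)=\sum_{j<n}\varphi_j(z)\overline{\varphi_j(\zeta)}=\frac{\varphi_n^*(z)\overline{\varphi_n^*(\zeta)}-\varphi_n(z)\overline{\varphi_n(\zeta)}}{1-z\bar\zeta},$$
where $\varphi_n^*(z)=z^n\overline{\varphi_n(1/\bar z)}$. On the circle, $|\varphi_n^*|=|\varphi_n|$.

The polynomial $P(e^{ix})=e^{inx/2}f(x)$ is orthogonal to $z,\dots,z^{n-1}$ in $L^2(w_n)$. Its expansion in $L^2(w)$ can thus be written as
$$P(z)=\langle P\overline{\varphi_n}w\rangle\,\varphi_n(z)+\langle Pw_n\rangle\,K(z,0)+\big\langle K(z,\cdot)\,P\,(w-w_n)\big\rangle .$$
Let $z=e^{ix}$ with $|x|\le\ell$. Since $\|\varphi_n\|_2\le1$, the first two terms are at most $C|\varphi_n(z)|$ in modulus. In the third, $|1-z\bar\zeta|\ge c\ell$ wherever $w\ne w_n$. It follows that
$$|f(x)|\le C\ell^{-1}|\varphi_n(e^{ix})|\qquad(|x|\le\ell),$$
and (10) gives the theorem. $\square$

**Corollary 10.** a) *For every $n\ge1$,*
$$cn^\gamma\le\sup_{w\in W_\Lambda}\|\varphi_n\|_\infty\le Cn^\gamma .$$

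b) *Given positive numbers $\varepsilon_n\to0$, there are a single weight $w\in W_\Lambda$ and a sequence $n_j\to\infty$ such that*
$$\|\varphi_{n_j}\|_\infty\ge\varepsilon_{n_j}n_j^\gamma,\qquad\|\varphi_{n_j}\|_{1/\gamma}\to\infty .$$
*In particular, $\{\varphi_n\}$ is bounded in $L^p$ for every $w\in W_\Lambda$ if and only if $p<1/\gamma$.*

c) *Let $1<p<\infty$. Then $S_ng\to g$ in $L^p$ for all $w\in W_\Lambda$ and all $g\in L^p$ if and only if $\gamma<1/p<1-\gamma$.*

*Proof.* Part a) follows from Theorem 5 and from Theorem 8 with $\ell=1$. For $n<C_0$, use $\|\varphi_n\|_\infty\ge\Lambda^{-1/2}$.

For b), choose disjoint arcs $|x-x_j|<2\ell_j$ with $\ell_j\le1$. Put $w(x)=w_{n_j}(x-x_j)$ on the $j$-th arc, and $w=1$ elsewhere. After a rotation, Theorem 8 applies to each arc, whatever the values of $w$ outside it. It suffices to take $n_j$ increasing and so large that
$$n_j\ell_j\ge C_0,\qquad \varepsilon_{n_j}\le c\ell_j,\qquad \ell_j(\log n_j\ell_j)^\gamma\ge j.$$

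In c), sufficiency follows from Theorem 6 once the expansion is taken in a complete system. On the circle the polynomials are dense only in the Hardy space $H^p$, so the statement is to be read in the usual way: for $g\in H^p$ it concerns $S_n$ itself, and for general $g\in L^p$ it concerns the symmetric sums $e^{-inx}S_{2n}(e^{inx}g)$. These are the orthogonal projections onto trigonometric polynomials of degree at most $n$, and they have the same norms as $S_{2n}$. Uniform boundedness and density give convergence in both cases.

For necessity, take the weight in b), with all $n_j$ even. Suppose $\max(p,p')\ge1/\gamma$. We have $\|\varphi_n\|_2\ge\Lambda^{-1/2}$, and $\varphi_n$ is bounded in $L^r$ for some $r>2$. Hölder's inequality then gives $\|\varphi_n\|_1\ge c$, so
$$\|\varphi_{n_j}\|_p\|\varphi_{n_j}\|_{p'}\to\infty .$$
Put $\Phi=e^{-in_jx/2}\varphi_{n_j}$, and let $\Delta$ be the difference of the symmetric sums of degrees $n_j/2$ and $n_j/2-1$. Then $\Delta$ is an orthogonal projection of rank two whose range contains $\Phi$. Since $\Delta$ annihilates trigonometric polynomials of lower degree, $\Phi=\Delta g_0$, where $g_0$ is the sum of the two extreme terms of $\Phi$. As $\|g_0\|_\infty\le2$, the norms of $\Delta$ are unbounded in $L^p$ for $p\ge1/\gamma$, and by duality for $p'\ge1/\gamma$. The uniform boundedness principle provides a divergent expansion. $\square$

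**Remark.** We do not decide whether the factor $\varepsilon_n$ in b) can be replaced by a constant, or whether weak type estimates hold at $p=1/\gamma$.

## 4. Weights of Chebyshev type with mass points on $[-1,1]$.

Let $1\le h\le\Lambda$ be measurable, and consider
$$d\mu=\frac{h(t)\,dt}{\pi\sqrt{1-t^2}},\qquad\nu=\mu+\sum_{i=1}^kM_i\delta_{a_i},$$
where $k\ge0$, $M_i>0$, and the $a_i$ are distinct points of $[-1,1]$. When $h$ is Dini continuous, the expansions for $\nu$ converge in $L^p(d\nu)$ for all $1<p<\infty$ ([GPRV, Corollary 6]). For measurable $h$ we obtain the following result.

**Theorem 11.** *The orthonormal polynomials $P_n$ of $\nu$ satisfy*
$$\max_{[-1,1]}|P_n|\le Cn^\gamma\qquad(n\ge1).$$
*If $\gamma<1/p<1-\gamma$, the partial sum operators of $\nu$ have norm at most $C$ in $L^p(d\nu)$. Here $C$ may also depend on the $a_i$ and $M_i$, but not on $h$ or $n$. Already for $k=0$, the statement fails for any smaller exponent of $n$ and for any other $p\in(1,\infty)$.*

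*Proof.* I) Suppose $k=0$, and write $p_n$ for the orthonormal polynomials of $\mu$. Put $w(x)=h(\cos x)$. If $f(x)=p_n(\cos x)$, then $(f,wf)$ is a $2n$-pair. If $f(x)$ is the $n$-th partial sum of a real function $g$, evaluated at $\cos x$, then $(f,w(f-g\circ\cos))$ is a $2n$-pair. Lemma 7 and duality give both bounds.

For sharpness, take $h(\cos x)=w_{2n}(x)$. The even function of Lemma 9, with $2n$ in place of $n$, is a bounded multiple of $p_n(\cos x)$. By (10), for large $n$,
$$\max_{[-1,1]}|p_n|\ge cn^\gamma,\qquad\|p_n\|_{L^{1/\gamma}(d\mu)}\ge c(\log n)^\gamma .$$
The difference of the partial sums of orders $n$ and $n-1$ has norm $\|p_n\|_{L^p(d\mu)}\|p_n\|_{L^{p'}(d\mu)}$. As in Corollary 10, $\|p_n\|_{L^1(d\mu)}\ge c$. These norms are therefore unbounded when $\max(p,p')\ge1/\gamma$.

II) Now let $k\ge1$. We may assume that $n$ is large. Denote by $K_n$ and $L_n$ the $n$-th kernels of $\mu$ and $\nu$. Put
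$$\mathbf k_n(t)=(K_n(t,a_i))_i,\qquad B_n=\big(\operatorname{diag}(M_i^{-1})+(K_n(a_i,a_j))_{i,j}\big)^{-1}.$$
The reproducing property gives Uvarov's formulas ([U]):
$$L_n(t,y)=K_n(t,y)-\mathbf k_n(t)^{\mathsf T}B_n\mathbf k_n(y),\qquad M_iL_n(t,a_i)=(B_n\mathbf k_n(t))_i,$$
$$P_n=\lambda_n\big(p_n-\mathbf k_{n-1}^{\mathsf T}B_{n-1}(p_n(a_i))_i\big),$$
where $\lambda_n=\int P_np_n\,d\mu$ satisfies $|\lambda_n|\le1$.

For real $y_1,\dots,y_k$,
$$\sum_{i,j}y_iy_jK_n(a_i,a_j)=\sup_{\deg R\le n}\frac{|\sum_iy_iR(a_i)|^2}{\int R^2d\mu}.$$
This quadratic form is thus at least $\Lambda^{-1}$ times the one for $h=1$. For $h=1$, its matrix divided by $n$ tends to a positive diagonal matrix. Hence $\|B_n\|\le C/n$. Comparison with $h=1$ also gives $|K_n(t,y)|\le2n+1$. Together with step I, these estimates prove the bound for $P_n$.

Let $\gamma<1/p<1-\gamma$. Nikolskii's inequality and step I give
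$$\Big|\int K_n(a_i,y)g(y)\,d\mu(y)\Big|\le Cn^{1/p'}\|g\|_{L^{p'}(d\mu)}.$$
So $\|K_n(\cdot,a_i)\|_{L^p(d\mu)}\le Cn^{1/p'}$, and the same holds with $p$ and $p'$ interchanged. Consequently the kernel $L_n-K_n$ defines an operator on $L^p(d\mu)$ of norm at most $Cn^{1/p'}n^{-1}n^{1/p}=C$.

We conclude that the operators with kernel $L_n$ are uniformly bounded on $L^p(d\mu)$, and that the functions $L_n(\cdot,a_i)$ are bounded in both $L^p(d\mu)$ and $L^{p'}(d\mu)$. By [GPRV, Lemma 1], these three conditions give the uniform boundedness of the partial sums in $L^p(d\nu)$. $\square$
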